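\documentclass[11pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\cH}{\mathcal{H}}
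\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Ga}{\Gamma}
\newcommand{\rr}{\mathsf{r}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tree}{tree}
\DeclareMathOperator{\cross}{cr}
\DeclareMathOperator{\ev}{ev}

\title{Cyclic tropical covers and top-weight cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be a prime and let $\mathcal{R}_{g,p}$ be the moduli space of connected \'etale $\mathbb{Z}/p\mathbb{Z}$-covers of smooth curves of genus $g$. For every $g\geq 2$ we determine the top-weight cohomology of $\mathcal{R}_{g,p}$ in degree $4g-5$, its virtual cohomological dimension. It is dual to the genus $g$ part of the free product of two copies of an explicit Lie algebra of cyclotomic Grothendieck--Teichm\"uller type. One copy comes from dilated tropical covers and the other from free ones. As an application, we show that these groups vanish for $p=2$ and grow exponentially with $g$ for every $p\geq 5$.
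\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The boundary of a moduli space of curves is organized by graphs, and these graphs compute part of the cohomology of the interior. Chan, Galatius, and Payne \cite{CGP} used the moduli space of tropical curves to express the top-weight cohomology of $\cM_g$ through Kontsevich's graph complex. Together with Willwacher's theorem \cite{Wil}, this gives an isomorphism
\begin{equation}\label{eq:CGP}
W_0H^{2g}_c(\cM_g,\QQ)\cong(\mathfrak{grt}_1)_g
\end{equation}
with a graded piece of the Grothendieck--Teichm\"uller Lie algebra. The left side is Poincar\'e dual to the top-weight part of $H^{4g-6}(\cM_g,\QQ)$. The next degree, $4g-5$, is the virtual cohomological dimension \cite{Harer}, and in that degree $\cM_g$ has no rational cohomology \cite{CFP,MSS}.

Now fix a prime $p$, and let $\cR_{g,p}$ be the moduli space of smooth complex curves $C$ of genus $g$ with a nonzero class in $H^1(C,\ZZ/p\ZZ)$, or equivalently with a connected \'etale $\ZZ/p\ZZ$-cover. For $p=2$ this is the Prym moduli space. Such covers degenerate to the tropical covers classified by Len, Ulirsch, and Zakharov \cite{LUZ}, which are dilated over one part of the base graph and free over the rest. El Maazouz, Helminck, R\"ohrle, Souza, and Yun \cite{EHRSY} studied the moduli space of these tropical covers as a route to the top-weight cohomology of $\cR_{g,p}$, and computed its homology in genus two. In this article we prove an analogue of \eqref{eq:CGP} for $\cR_{g,p}$ in every genus. It differs from \eqref{eq:CGP} in two ways: the Lie algebra appears in the virtual cohomological dimension itself, and it appears twice.

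\subsection*{The top cohomology of the space of cyclic covers}
Trivalent trees with leaves labelled by a finite set, modulo antisymmetry and the IHX relation, form Drinfeld's Lie algebra of special derivations. We say that a tree with $g+1$ leaves has \emph{genus} $g$. Take the set of labels to be $\ZZ/p\ZZ$, and let $u$ be a translation-invariant combination of trees. Replace each label by the sum of two copies of itself, and discard the trees that use only one copy. We require the result to be a Lie polynomial in the invariant one-edge trees joining the two copies. The solutions $u$, modulo two central elements of genus one, form a graded Lie algebra $\fc_p$ (Definition~\ref{def:c}). We call it the \emph{cyclotomic Lie algebra}, since its defining condition is a form of Enriquez's mixed pentagon equation (Remark~\ref{rem:pentagon}).

\begin{maintheorem}[Theorem~\ref{thm:free} and Corollary~\ref{cor:main}]\label{main:A}
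For every prime $p$ and every $g\geq 2$ there is an isomorphism
\[
W_0H_c^{2g-1}(\cR_{g,p},\CC)\cong(\fc_p*\fc_p)_g,
\]
where $*$ is the free product of Lie algebras. Equivalently, the top-weight cohomology $\Gr^W_{6g-6}H^{4g-5}(\cR_{g,p},\CC)$ is dual to $(\fc_p*\fc_p)_g$.
\end{maintheorem}

The bracket on the right corresponds to grafting graphs along bridges. The first factor comes from flows that record dilation, and the second from the Fourier transforms of free covers. The theorem says that these two sources generate everything, and that they satisfy no relations with each other.

\subsection*{Growth and vanishing}
Write $b_{g,p}$ for the dimension of the space in Theorem~\ref{main:A}.

\begin{maintheorem}[Theorem~\ref{thm:growth}]\label{main:B}
Let $g\geq2$. Then $b_{g,2}=0$. If $p\geq5$ and $m=2\lfloor (p+1)/4\rfloor$, then
\[
\frac1g\sum_{d\mid g}\mu(d)\,m^{g/d}\leq b_{g,p}\leq(2p)^g.
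\]
In particular, for $p\geq 5$ the group $H^{4g-5}(\cR_{g,p},\QQ)$ is nonzero for all $g\geq2$, and its dimension grows at least exponentially with $g$.
\end{maintheorem}

The lower bound also holds for covers of any cyclic order divisible by $p$, because their moduli space is a finite cover of $\cR_{g,p}$. Theorem~\ref{main:A} includes $p=3$, but we have not decided whether $\fc_3$ is zero. We make no claim about the lower weights.

\subsection*{Earlier and related works}
In genus two, Theorem~\ref{main:A} gives the number found in \cite[Theorem~C]{EHRSY} by a cell-by-cell calculation (Example~\ref{ex:genus2}). We are not aware of an earlier calculation of $b_{g,p}$ for general $g$. The boundary strata of spaces of Galois covers are described in \cite{BR,LUZ}, and Proposition~\ref{prop:compare} rederives the part of this description that we need. Weight zero cohomology has also been studied for hyperelliptic curves \cite{BCK} and for abelian surfaces with level structure \cite{ABBCV}.

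Fullarton and Putman \cite{FP} showed that moduli spaces of curves with \emph{full} level structure have a great deal of cohomology in degree $4g-5$; see also \cite{BBP}. Their results are lower bounds for covers of $\cM_g$ whose degrees are far larger than $p^{2g}-1$. On the arithmetic side, Goncharov \cite{Gon1,Gon2} related the part of the level $p$ Galois Lie algebra in which weight equals depth to the cohomology of $\Gamma_1(m;p)\subset GL_m(\ZZ)$. Theorem~\ref{main:A} can be seen as a counterpart of this relation for mapping class groups.

Several of our tools come from the theory of graph complexes. Graphs with external vertices, and the cancellation against univalent external vertices, are due to Kontsevich \cite{Kon} and Lambrechts--Voli\'c \cite{LV}. Internally connected graphs and their relation with special derivations are due to \v Severa and Willwacher \cite{SW}, and Section~\ref{sec:red} adapts ideas from \cite{SW,Wil} to graphs with flows. The grafting bracket is the usual bracket of hairy graphs \cite{KWZ}. What we add is a model in which dilated and free covers play symmetric roles, together with a Mayer--Vietoris argument that separates them.

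\section{Tropical covers and bicolored graphs}\label{sec:graphs}

In this section we describe a graph complex that computes the weight zero cohomology of spaces of cyclic covers. We write $\fA=\ZZ/p\ZZ$ and fix a primitive $p$-th root of unity $\zeta$. All vector spaces are complex. Graphs may have legs, and each vertex carries a genus. A vertex of genus $\gamma$ and valency $n$ is \emph{stable} if $2\gamma-2+n>0$.

\subsection{Bicolored graphs}
A \emph{flow} is an $\fA$-valued function on half-edges, including legs, that takes opposite values on the two halves of each edge and sums to zero at each vertex. It \emph{touches} a vertex if it is nonzero on a half-edge at that vertex.

\begin{definition}
A \emph{bicolored graph} is a graph with two flows $\eta$ and $\chi$, in which each vertex is \emph{red}, \emph{blue}, or \emph{neutral}, subject to the following conditions.
\begin{enumerate}[(i)]
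\item A vertex is neutral if and only if it has genus zero and neither flow touches it.
\item The flow $\eta$ touches only red vertices, and the flow $\chi$ touches only blue vertices.
\end{enumerate}
\end{definition}

Regard the colors neutral, red, and blue as the basis $1,\rr,\bb$ of a commutative algebra with $\rr^2=\rr$, $\bb^2=\bb$, and $\rr\bb=0$. To define the contraction $\Ga/e$, contract the underlying graph and restrict the flows. If $e$ is not a loop, the new vertex receives the product of the colors of the ends of $e$. If $e$ is a loop, the color of its vertex is multiplied by $\rr+\bb$. Thus $\Ga/e=0$ if $e$ joins a red and a blue vertex, while $\Ga/e$ is a sum of two graphs if $e$ is a loop at a neutral vertex.

For $a\in\fA^k$, let $F(g,k,a)$ be spanned by the connected stable bicolored graphs of genus $g$ with $k$ numbered legs, such that $\eta=a_i$ and $\chi=0$ on the $i$-th leg. The edges are ordered, and reordering them multiplies a graph by the sign of the permutation. We grade by the number of edges and set
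\[
\partial\Ga=\sum_i(-1)^{i-1}\Ga/e_i .
\]
Contractions commute, so $\partial^2=0$. A \emph{cochain} is a linear function on graphs, and $\delta$ is the transpose of $\partial$.

\subsection{Comparison with algebraic covers}
Let $\cH_{g,k}(a)\to\cM_{g,k}$ be the finite \'etale cover that parametrizes the classes in $H^1(C\setminus\{p_1,\dots,p_k\},\fA)$ with local monodromy $a_i$ at $p_i$. We include the zero class when $a=0$.

\begin{proposition}\label{prop:compare}
We have $H^j(F(g,k,a))\cong W_0H^j_c(\cH_{g,k}(a),\CC)$ for all $j$.
\end{proposition}

\begin{proof}
Admissible covers give a compactification with normal crossings boundary \cite{ACV}. By \cite[Theorem~5.8]{CGP} and Poincar\'e duality, $W_0H_c^*$ is computed by the augmented cellular cochains of the boundary complex, where strata of codimension $j$ contribute in degree $j$.

Fix a surface $\Sigma$ of genus $g$ with $k$ punctures, and let $\Phi\subseteq H^1(\Sigma,\fA)$ be the set of classes with the given local monodromies. A stable graph $G$ is dual to a multicurve, which cuts $\Sigma$ into pieces $\Sigma_v$. Let $\Lambda_G$ be the group of mapping classes that preserve each of its curves and their sides. This is the orbifold fundamental group of a deleted neighborhood of the stratum of $G$ with labelled half-edges. Hence the cells over $G$ correspond to the orbits of $\Lambda_G$ on $\Phi$. A cellular cochain is therefore a collection of functions in $(\CC^\Phi)^{\Lambda_G}$, compatible with isomorphisms and alternating in the edges. The coboundary is the alternating sum of the inclusions $(\CC^\Phi)^{\Lambda_{G/e}}\subseteq(\CC^\Phi)^{\Lambda_G}$.

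We first list the orbits. For $\varphi\in\Phi$, let $\eta(\varphi)$ be the flow given by the values of $\varphi$ on the boundary circles and punctures of the pieces. Let $Z(\varphi)$ be the set of vertices with $\varphi|_{\Sigma_v}=0$. Over these vertices, $\varphi$ is pulled back from a class $\xi(\varphi)\in H^1(G[Z(\varphi)],\fA)$ on the induced subgraph. (This is the dilated cohomology group of \cite{LUZ}, and the vertices outside $Z(\varphi)$ are the dilated ones.) A triple $(\eta,Z,\xi)$ occurs exactly when $Z$ contains no vertex touched by $\eta$ and contains all the other vertices of genus zero.

We claim that the triple determines the orbit. The mapping class group of $\Sigma_v$ acts transitively on the nonzero classes with given boundary values. If these values vanish, this is the transitivity of the symplectic group on nonzero vectors. If one of them is nonzero, pushing that boundary component around the handles changes the values on the handles arbitrarily. So consider two classes with the same triple and the same restrictions to all pieces. Their difference lies in the kernel of $H^1(G,\fA)\to H^1(G[Z],\fA)$, which is spanned by the classes $e^*$ of the edges having an end $v\notin Z$. If $\eta(e)\neq0$, the Dehn twist about $e$ adds a nonzero multiple of $e^*$ to $\varphi$. If $\eta(e)=0$, choose a simple closed curve $\alpha$ in $\Sigma_v$ with $\varphi(\alpha)\neq0$, and let $\alpha'$ be a band sum of $\alpha$ with the boundary circle of $e$. Then $T_\alpha T_{\alpha'}^{-1}$ adds $\pm\varphi(\alpha)e^*$. Since $p$ is prime, the claim follows.

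Now let $\Ga$ be a bicolored structure on $G$. Let $Z$ be the set of its vertices that are not red, and let $\beta$ be the sum of the genera of its blue vertices. Put
\[
f_\Ga(\varphi)=\begin{cases}p^{\beta}\zeta^{\langle\xi(\varphi),\chi\rangle}&\text{if }\eta(\varphi)=\eta\text{ and }Z(\varphi)\supseteq Z,\\ 0&\text{otherwise.}\end{cases}
\]
Here $\chi$ ranges over $H_1(G[Z],\fA)$. By Fourier inversion and triangularity in $Z$, the $f_\Ga$ form a basis of $(\CC^\Phi)^{\Lambda_G}$.

Finally, let $\bar\Ga$ be a bicolored structure on $G/e$, and let $v$ be the vertex to which $e$ is contracted. We expand $f_{\bar\Ga}$ in the basis for $G$. If $e$ is not a loop, both flows extend uniquely over $e$, and $\varphi$ vanishes on $\Sigma_v$ if and only if it vanishes on the two smaller pieces. So $f_{\bar\Ga}=f_\Ga$ for the unique $\Ga$ with $\Ga/e=\bar\Ga$. If $e$ is a loop and $v$ is red, we obtain the sum over the $p$ values of $\eta$ on $e$. If $e$ is a loop and $v$ is blue, then $\varphi$ vanishes on $\Sigma_v$ if and only if it vanishes on the smaller piece and $\xi(e)=0$. The indicator function of the last condition is $p^{-1}\sum_c\zeta^{c\xi(e)}$, so we obtain the sum over the $p$ values of $\chi$ on $e$. In all cases $f_{\bar\Ga}$ is the sum of the $f_\Ga$ such that $\bar\Ga$ occurs in $\Ga/e$. This is the formula for $\delta$.
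\end{proof}

By \cite{Harer}, the virtual cohomological dimension of $\cM_{g,k}$ is $4g-4+k$ when $g,k\geq1$, and $k-3$ when $g=0$. Poincar\'e duality gives the following.

\begin{corollary}\label{cor:Harer}
If $g,k\geq1$, then $H^j(F(g,k,a))=0$ for $j<2g-2+k$. The cohomology of $F(0,k,a)$ is concentrated in degree $k-3$.
\end{corollary}

\subsection{Red graphs}
The graphs with a blue vertex span a subcomplex, and we denote the quotient by $F^\red(g,k,a)$.

\begin{lemma}\label{lem:section}
The projection $F(g,k,a)\to F^\red(g,k,a)$ has a section $\sigma$ that is a chain map. In particular, Corollary~\ref{cor:Harer} also holds for $F^\red(g,k,a)$.
\end{lemma}

\begin{proof}
Define $\sigma$ by replacing every loop at a neutral vertex by a difference of two terms: the loop itself, minus the same loop with $\chi=\pm1$ on its two halves and with its vertex colored blue. This commutes with contracting the loop, because $(\rr+\bb)-\bb=\rr$. It commutes with merging the vertex into a red vertex, because $\rr\bb=0$. The only other way in which a contraction can change the set of loops at neutral vertices is by contracting one of two parallel edges between neutral vertices. A graph with such a pair of edges is zero, since swapping them is an odd automorphism.
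\end{proof}

\section{The cyclotomic Lie algebra}\label{sec:lie}

In this section we define $\fc_p$ and prove a lemma that weakens its defining condition.

\subsection{Special derivations}
Let $X$ be a finite set and let $R=\CC^X$ be its algebra of functions. Consider trees all of whose vertices are leaves or trivalent, with a cyclic order at each trivalent vertex and a label in $R$ at each leaf. Let $\fs(R)$ be their span, modulo multilinearity, antisymmetry, and the IHX relation. It is graded by genus, the number of leaves minus one. We write $(r,r')$ for the one-edge tree with labels $r$ and $r'$.

The bracket of two trees is a sum over all choices of one leaf from each. The two chosen leaves are fused into a trivalent vertex, which receives a new leaf labelled by the product of their labels. This makes $\fs(R)$ the Lie algebra of special derivations of the free Lie algebra on $X$; see \cite{Dri} and \cite[Section~5]{SW}. Multiplicative linear maps of label algebras induce Lie homomorphisms.

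\emph{Rooting} a tree at a leaf turns it into a Lie monomial in the other labels. In particular, a tree of genus at least two vanishes if all its labels are equal. Fix a basis of $R$. If $u$ is homogeneous with respect to the multiset of labels and involves the label $r$, then $u$ is determined by the sum of its rootings at the leaves labelled $r$. Indeed, restoring the root gives a nonzero multiple of $u$.

\subsection{The defining equation}
From now on $R=\CC^\fA$, with basis of idempotents $\varepsilon_c$ and Fourier basis $z_a=\sum_c\zeta^{ac}\varepsilon_c$, so that $z_az_b=z_{a+b}$. Primes denote the labels from the second factor of $R\times R$. The group $\fA$ acts by translations, and we put
\[
\fs=\fs(R)^\fA,\qquad\fs^{(2)}=\fs(R\times R)^\fA .
\]
These spaces are spanned by the trees labelled by Fourier basis elements whose indices sum to zero. Such a labelling is the same thing as a flow on the tree. Let $\ft\subseteq\fs^{(2)}$ be the Lie subalgebra generated by the elements $t_a=(z_a,z'_{-a})$ for $a\in\fA$, and define
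\[
\cross\colon\fs\longrightarrow\fs^{(2)},\qquad\cross(u)=u(z+z')-u(z)-u(z').
\]

The genus one part of $\fs$ has the basis $\ell_a=(z_a,z_{-a})$, indexed by $\fA/\pm$. We have $\cross(\ell_a)=t_a+t_{-a}$. The element $\ell_0=(1,1)$ is central by the IHX relation, and $\kappa=\sum_{a\in\fA}\ell_a=p\sum_c(\varepsilon_c,\varepsilon_c)$ is central by antisymmetry.

\begin{definition}\label{def:c}
Let $\widetilde\fc=\{u\in\fs\mid\cross(u)\in\ft\}$. The \emph{cyclotomic Lie algebra} is $\fc=\fc_p=\widetilde\fc/\langle\ell_0,\kappa\rangle$.
\end{definition}

We show in Proposition~\ref{prop:red} that $\widetilde\fc$ is closed under the bracket. Once $p$ is fixed, subscripts denote the genus. The genus one part of $\fc$ has dimension $q-1$, where $q=\lfloor p/2\rfloor$.

Let $\rho$ be the map from $\fs^{(2)}$ to the free Lie algebra on the $z_a$ that keeps the trees with exactly one primed leaf and roots them at that leaf. It is a Lie homomorphism on the span of the trees having a primed leaf, and $\rho(t_a)=z_a$. Hence $\ft$ is free and $\rho$ is injective on $\ft$. Let $\tau$ exchange primed and unprimed labels, and let $\nu$ send $z_a$ to $z_{-a}$. Since $\tau t_a=t_{-a}$, we have $\rho\tau=\nu\rho$ on $\ft$.

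\begin{lemma}\label{lem:symmetry}
Let $u\in\fs$ and $\theta\in\ft$ have genus $g\geq2$. Suppose that $\cross(u)-\theta$ is a combination of trees in which every primed label is $z_0'$. Then $\nu u=u$ and $\cross(u)=\theta$.
\end{lemma}

\begin{proof}
Put $\psi=\rho(\cross(u))$, which is the sum of all rootings of $u$. The element $\rho\tau(\cross(u)-\theta)$ is a Lie polynomial of degree $g$ in $z_0$ alone, so it vanishes. As $\cross(u)$ is $\tau$-invariant, we get $\rho\tau\theta=\psi$ and hence $\rho\theta=\nu\psi$. Therefore $\psi-\nu\psi=\rho(\cross(u)-\theta)$ involves only monomials whose indices sum to zero. In other words, the sum of the rootings of $u-\nu u$ at the label $z_a$ vanishes for each $a\neq0$. So $u-\nu u$ involves only the label $z_0$, and is zero.

It follows that $\rho\theta=\psi=\rho\tau\theta$, so $\theta=\tau\theta$. Thus $\cross(u)-\theta$ is $\tau$-invariant, and involves only the labels $z_0$ and $z_0'$. The component of $\cross(u)$ of this kind is zero, because the component of $u$ involving only $z_0$ is zero. For $\theta$, note that a bracket involving some $t_a$ with $a\neq0$ consists of trees with a nonzero flow. So the component of $\theta$ of this kind is a Lie polynomial in $t_0$ alone, and is zero as well.
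\end{proof}

\begin{remark}\label{rem:pentagon}
For $u\in\widetilde\fc$ and $\psi=\rho(\cross(u))$, the defining condition reads $\cross(u)=\psi(t)$. Taking one component of this special derivation gives the equation $\psi^{1,23}+\psi^{2,3}=\psi^{12,3}+\psi^{1,2}$. This is the linearized mixed pentagon equation of Enriquez \cite{Enr}, in the case where the associator term is zero and $\psi$ does not involve the generator attached to the origin. We do not use this observation.
\end{remark}

\section{Rooted graphs}\label{sec:rooted}

In this section we construct a Lie algebra $\fL$ from graphs with one leg, and let it act on three complexes of rooted graphs. From now on, the \emph{degree} of a graph of genus $g$ is its number of edges minus $2g$. We put
\[
F=\bigoplus_{g\geq1}F(g,1,0),\qquad\fL=H^{-1}(F),
\]
so that $\fL_g=W_0H_c^{2g-1}(\cH_{g,1}(0),\CC)$. All our complexes are finite-dimensional in each genus, and duals are taken genus by genus. A cochain on a quotient complex is also regarded as a cochain on the original complex.

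\begin{example}\label{ex:genus1}
In genus one, $F$ is spanned by a red and a blue vertex in degree $-2$, and by one neutral loop, $q$ red loops, and $q$ blue loops in degree $-1$. So $H^{-2}(F)_1=0$ and $\dim\fL_1=2q-1$. Let $\lambda\in\fL_1$ be the class of the cochain dual to the neutral loop. Let $\omega$ be the cycle obtained from the neutral loop by subtracting the red and the blue loop with flow $\pm1$. Then $\lambda(\omega)=1$, so $\lambda\neq0$.
\end{example}

\subsection{The complexes}
A \emph{rooted graph} is a connected bicolored graph without legs, with a distinguished vertex, the \emph{root}, such that all other vertices are stable. Rooted graphs span a complex $K$, with the same differential as before. In genus zero there is only the one-vertex graph.

A rooted graph is an \emph{antenna} if its root has genus zero and valency one. By attaching a leg to the root, we identify the other rooted graphs of positive genus with the generators of $F$. For $\Ga\in F$, let $\widehat\Ga$ be the antenna obtained by turning the leg into an edge, placed first, that ends at a new root. Then
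\begin{equation}\label{eq:cone}
\partial\widehat\Ga=\Ga-\widehat{\partial\Ga},
\end{equation}
so $K$ is acyclic in positive genus. For a cochain $x$ on $F$, let $\widehat x$ be the cochain supported on antennas with $\widehat x(\widehat\Ga)=x(\Ga)$.

Let $K_\rr$, $K_\bb$, and $K_0$ be the quotients of $K$ spanned by the graphs whose root is not blue, not red, and neutral, respectively. Exchanging the two colors and the two flows identifies $K_\rr$ with $K_\bb$. The exact sequence $0\to K\to K_\rr\oplus K_\bb\to K_0\to0$ shows that
\begin{equation}\label{eq:MV}
H^j(K_0)\cong H^j(K_\rr)\oplus H^j(K_\bb)\quad\text{in positive genus.}
\end{equation}

Gluing at the root makes $K_\rr$ and $K_0$ into commutative differential graded algebras, which are free as graded algebras. The generators are the graphs whose root has genus zero and which remain connected when the root point is deleted. For $K_\rr$ there is one more generator, the red vertex of genus one. We write $I_\rr$ and $I_0$ for the complexes of indecomposables. The powers of the augmentation ideal filter each algebra, with graded pieces the symmetric powers of its complex of indecomposables. By induction on the genus, a map of such free algebras is a quasi-isomorphism if and only if it is one on indecomposables.

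We also write $K^\red$ and $I^\red$ for the quotients without blue vertices. The formula of Lemma~\ref{lem:section}, applied at the vertices other than the root, defines sections $\sigma\colon K^\red\to K_\rr$ and $\sigma\colon I^\red\to I_\rr$ that are chain maps.

\subsection{Counting hairs}
A \emph{hair} is a half-edge at the root.

\begin{lemma}\label{lem:hair}
In genus $g\geq2$, the differential of $I_\rr$ does not decrease the number of hairs. The associated graded piece with $k\leq g$ hairs has no cohomology in negative degrees. The piece with $g+1$ hairs consists of trees with all leaves glued to the root, and its cohomology is $\fs_g$, placed in degree $-1$. The same holds for $I^\red$.
\end{lemma}

\begin{proof}
Contracting an edge at the root either gives a decomposable graph or increases the number of hairs. So the piece with $k$ hairs is obtained from $\bigoplus_aF(\gamma,k,a)$, where $\gamma=g-k+1$, by taking coinvariants for the sign-twisted action of $S_k$. A graph with $j$ edges in $F(\gamma,k,a)$ contributes in degree $j+k-2g=j-(2\gamma-2+k)$. Now apply Corollary~\ref{cor:Harer} and Lemma~\ref{lem:section}. For $\gamma=0$, the top cohomology is the span of trivalent trees modulo the IHX relation, and the flows on the hairs provide the labels $z_a$. We use the sign conventions of \cite[Section~5]{SW}.
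\end{proof}

For a cochain $y$ of degree $-1$, let $\tree(y)\in\fs$ be the class of its restriction to trees. In genus one, the trees are the loops at the root. The graded pieces in Lemma~\ref{lem:hair} split further according to the multiset of flows on the hairs. Hence, in genus $g\geq2$, the map $\tree$ is injective on $H^{-1}$ of the cochain complex of $I_\rr$ or $I^\red$. It remains injective if we first divide by the cochains supported on antennas, or by those supported on graphs with neutral root.

\begin{lemma}\label{lem:vanish}
\begin{enumerate}[(i)]
\item The complexes $I_0$, $K_0$, $I_\rr$, and $K_\rr$ have no homology in negative degrees.
\item In positive genus, the map $H_0(K_0)\to H_0(I_0)$ is surjective, and any homogeneous lifts of a basis generate the algebra $H_0(K_0)$. The same holds for $K_\rr$ and $I_\rr$.
\item The map $\fL\to H^0(I_0)$, $x\mapsto\widehat x$, has kernel $\CC\lambda$. In genus one it is surjective.
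\end{enumerate}
\end{lemma}

\begin{proof}
In genus $g\geq2$, the trees in $I_0$ have all labels equal to $z_0$, so the piece with $g+1$ hairs is acyclic. By Lemma~\ref{lem:hair}, neither $I_0$ nor its subcomplex spanned by graphs with at least two hairs has cohomology in negative degrees. This proves (iii) in genus $g\geq2$. In genus one, $I_0$ is spanned by the antennas and by one loop at the root, whose dual cochain has coboundary $\widehat\lambda$. So its cohomology is $\fL_1/\CC\lambda$ in degree zero, by Example~\ref{ex:genus1}.

We have proved (iii), and (i) for $I_0$. The filtration by powers of the augmentation ideal gives (i) for $K_0$, and then \eqref{eq:MV} gives it for $K_\rr$. Suppose that $g$ is the least genus in which $I_\rr$ has homology in a degree $j<0$. In genus $g$, the decomposable part of $K_\rr$ has no homology in negative degrees. So $H_j(K_\rr)\to H_j(I_\rr)$ is surjective, a contradiction. This proves (i).

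By (i), the graded pieces of the filtration have no homology in negative degrees, and their homology in degree zero is $\Sym^nH_0(I_0)$ or $\Sym^nH_0(I_\rr)$. The filtration is finite in each genus, and (ii) follows.
\end{proof}

\subsection{Grafting}
Cutting a bridge $e$ of a rooted graph $\Ga$ leaves two parts. Let $\Ga^e$ be the part containing the root, with $e$ removed. Let $\Ga_e\in F$ be the other part, with $e$ as its leg. Both flows vanish on $e$, so no colors change. For a cochain $x$ on $F$, define
\[
B_x\Ga=\sum_ex(\Ga_e)\,\Ga^e .
\]
Here the edges of $\Ga$ are ordered as $e,\Ga_e,\Ga^e$, and we omit the terms in which $\Ga^e$ has an unstable vertex other than the root. If $x$ has degree $-1$, then $B_x$ has degree zero and induces a derivation of each of $K_0$, $K_\rr$, $K_\bb$, and $K^\red$. Let $A_x$ be the transpose of $B_x$, and let $\mathbf1$ be the cochain dual to the one-vertex graph of genus zero. Then $A_x\mathbf1=\widehat x$. For $x$ and $x'$ of degree $-1$, extended by zero from $F$ to $K$, put
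\[
[x,x'](\Ga)=x'(B_x\Ga)-x(B_{x'}\Ga)\qquad(\Ga\in F).
\]

\begin{lemma}\label{lem:graft}
This bracket makes $\fL$ a Lie algebra. The operators $A_x$ define actions of $\fL$ on $H^0(K_0)$, $H^0(K_\rr)$, and $H^0(K_\bb)$, for which the maps in \eqref{eq:MV} are equivariant.
\end{lemma}

\begin{proof}
The graded commutator of $\partial$ and $B_x$ is $\pm B_{\delta x}$. Indeed, the contractions inside $\Ga_e$ produce $B_{\delta x}$. The contractions inside $\Ga^e$ cancel between the two compositions, except when $e$ is attached to a trivalent vertex of genus zero other than the root. In that case the term of $e$ is omitted from $B_x\Ga$, and it appears twice in $B_x\partial\Ga$, once for each of the other two edges at that vertex. These two terms are equal graphs with opposite signs.

In $B_{x'}B_x\Ga$, the terms in which two disjoint branches are removed are symmetric in $x$ and $x'$. The remaining terms, in which the first branch is attached to the second, add up to $B_{x'\circ B_x}\Ga$. Hence $[A_x,A_{x'}]=A_{[x,x']}$. Since $A_x\mathbf1=\widehat x$ determines $x$, the bracket satisfies the Jacobi identity and descends to cohomology.
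\end{proof}

\section{Red graphs and the cyclotomic Lie algebra}\label{sec:red}

In this section all graphs are without blue vertices. We identify $\fL^\red=H^{-1}(F^\red)$, where $F^\red=\bigoplus_gF^\red(g,1,0)$, with a central extension of $\fc$. By Lemma~\ref{lem:section}, $\fL^\red$ is a Lie subalgebra of $\fL$. Formula \eqref{eq:cone} shows that $K^\red$ is acyclic in positive genus, and therefore $I^\red$ is acyclic.

\subsection{Graphs with two roots}
Let $K^{(2)}$ be spanned by graphs with two distinct roots, numbered $1$ and $2$, in which every component contains a root and all other vertices are stable. The flow need not sum to zero at the roots. The differential does not contract edges that join the two roots. The genus and the degree are those of the graph obtained by identifying the roots. Let $K^{(2)}_0$ be the quotient spanned by the graphs in which the second root has genus zero and is not touched by the flow.

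Both complexes are free commutative differential graded algebras, as before. Let $J$ and $J_0$ be the direct summands of their indecomposables spanned by the graphs that meet both roots. Lemma~\ref{lem:hair} and its proof apply to $J$, with $\fs_g$ replaced by the span in $\fs^{(2)}_g$ of the trees with both primed and unprimed leaves. In genus one, $J$ is spanned by the $p$ edges joining the roots, which we again call $t_a$.

For one or two roots, let $y$ and $y'$ be cochains of degree $-1$ that vanish on decomposable graphs. Let $y\cdot y'$ be their product in the symmetric algebra, a cochain supported on products of two generators. Then
\begin{equation}\label{eq:product}
\delta(y\cdot y')=\delta y\cdot y'-y\cdot\delta y'+\{y,y'\},
\end{equation}
where $\{y,y'\}$ vanishes on decomposable graphs. It is dual to the contractions that split a generator into two factors. On trivalent trees this operation is the bracket of Section~\ref{sec:lie}, as in \cite[Section~5]{SW}. Thus $\tree\{y,y'\}=[\tree y,\tree y']$, up to an overall sign that we absorb into the identification.

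\begin{lemma}\label{lem:tworoots}
The map $\tree$ is an isomorphism from $H^{-1}(J)$ onto $\ft$. The complex $J_0$ is acyclic in genus at least two.
\end{lemma}

\begin{proof}
Let $V$ be the span of the edges $t_a$. Consider the graphs in $K^{(2)}$ whose second root has genus zero and is either isolated or univalent and joined to the first root. They span the subcomplex $K^\red\otimes(\CC\oplus V)$. If the second root of $\Ga$ has positive genus or valency at least two, form $\widehat\Ga$ by making it an ordinary vertex and joining it to a new second root. The new edge carries the unique flow that balances the old root. The graphs $\Ga$ and $\widehat\Ga$ form a basis of the quotient complex, and \eqref{eq:cone} holds there. So the quotient is acyclic, and $K^{(2)}$ has homology $\CC\oplus V$.

Sending all generators other than the $t_a$ to zero therefore gives a quasi-isomorphism from $K^{(2)}$ to the square-zero algebra $\CC\oplus V$. Another free resolution of this algebra is the Chevalley--Eilenberg complex of the free Lie algebra on $p$ generators, and any two free resolutions have quasi-isomorphic indecomposables. The indecomposables of $K^{(2)}$ are the sum of $J$ and two copies of the acyclic complex $I^\red$. Hence $H^{-1}(J)$ has the same dimension as $\ft$ in every genus. The map $\tree$ is injective on $H^{-1}(J)$. Its image contains the $t_a$ and is closed under brackets by \eqref{eq:product}, so the image is $\ft$.

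For the second statement, apply the same cancellation to the first root in $K_0^{(2)}$. It shows that the inclusion of the free subalgebra generated by $t_0$ and the generators that meet only the second root is a quasi-isomorphism. Passing to indecomposables, we see that $J_0$ has the same homology as $\CC t_0$.
\end{proof}

\subsection{Extending trees to cocycles}
In genus at least two, identifying the roots is a chain map $J\to I^\red$. We denote its transpose by $\cross$, since $\tree(\cross(y))=\cross(\tree(y))$.

\begin{proposition}\label{prop:extend}
For $u\in\fs$ of genus $g\geq2$, the following are equivalent.
\begin{enumerate}[(a)]
\item There is a cochain $y$ of degree $-1$ on $I^\red$ such that $\tree(y)=u$ and $\delta y$ is supported on antennas.
\item There is a cochain $y$ of degree $-1$ on $I^\red$ such that $\tree(y)=u$ and $\delta y$ is supported on graphs with neutral root.
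\item $u\in\widetilde\fc$.
\end{enumerate}
\end{proposition}

\begin{proof}
Clearly (a) implies (b). Assume (b). Then $\delta\cross(y)=\cross(\delta y)$ is a cocycle on $J_0$. By Lemma~\ref{lem:tworoots} it equals $\delta y_0$ for a cochain $y_0$ on $J_0$. So $\cross(y)-y_0$ is a cocycle on $J$, and $\theta=\tree(\cross(y)-y_0)$ lies in $\ft$. The difference $\cross(u)-\theta=\tree(y_0)$ has all its primed labels equal to $z_0'$. Lemma~\ref{lem:symmetry} gives $\cross(u)=\theta$, which is (c).

Assume (c), and let $y$ be any cochain of degree $-1$ with $\tree(y)=u$. There are no trees in degree zero, so $\delta y$ is supported on graphs with at most $k$ hairs for some $k\leq g$. It suffices to show that $k$ can be lowered whenever $k\geq2$.

Let $o$ be the restriction of $\delta y$ to the graphs with $k$ hairs. It is a cocycle in the corresponding graded piece. By Lemma~\ref{lem:tworoots} there is a cocycle $y_1$ on $J$ with $\tree(y_1)=\cross(u)$. The cochain $y_2=\cross(y)-y_1$ satisfies $\tree(y_2)=0$, and $\delta y_2=\cross(\delta y)$ is supported on graphs with at most $k$ hairs. By Lemma~\ref{lem:hair} for $J$, we may subtract coboundaries from $y_2$, one graded piece at a time, until it too is supported on graphs with at most $k$ hairs. Hence $\cross(o)$ is a coboundary in the graded piece of $J$ with $k$ hairs.

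On this piece, identifying the roots has a section that is a chain map: average over the $2^k-2$ ways of distributing the hairs so that both roots are used. Therefore $o$ is itself a coboundary. Subtracting a suitable cochain with $k$ hairs from $y$ lowers $k$ and does not change $\tree(y)$.
\end{proof}

\begin{proposition}\label{prop:red}
The subspace $\widetilde\fc\subseteq\fs$ is a Lie subalgebra, and there is an isomorphism of graded Lie algebras $\fL^\red\cong\widetilde\fc/\CC\kappa$ that sends $\lambda$ to a multiple of $\ell_0$. In particular, $\lambda$ is central in $\fL^\red$ and $\fL^\red/\CC\lambda\cong\fc$.
\end{proposition}

\begin{proof}
Let $x$ be a cocycle of degree $-1$ on $F^\red$. As $I^\red$ is acyclic, $\widehat x=\delta y$ for a cochain $y$ on $I^\red$. This identifies $\fL^\red$ with $H^{-1}$ of the cochains on $I^\red$ modulo those supported on antennas. We send $x$ to $-\tree(y)$. In genus at least two this map is injective by Lemma~\ref{lem:hair}, and its image is $\widetilde\fc$ by Proposition~\ref{prop:extend}. In genus one, the cochain dual to a loop corresponds to a multiple of $\ell_a$. The only relation is the coboundary of the cochain dual to the red vertex of genus one, which corresponds to a multiple of $\kappa$.

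It remains to compare brackets. Let $\delta y=\widehat x$ and $\delta y'=\widehat{x'}$, and consider the cochain
\[
y''=A_xy'-A_{x'}y-\delta(y\cdot y')
\]
on $K^\red$. By Lemma~\ref{lem:graft}, $\delta y''=\widehat{[x,x']}$. On decomposable graphs, $A_xy'$ agrees with $\widehat x\cdot y'$, and $A_{x'}y$ agrees with $y\cdot\widehat{x'}$. So \eqref{eq:product} shows that $y''$ is a cochain on $I^\red$. A tree with its leaves glued to the root has no bridges, so $A_xy'$ and $A_{x'}y$ vanish on trees. Therefore $\tree(y'')=-[\tree y,\tree y']$, as required.
\end{proof}

\section{The free product theorem}\label{sec:free}

In this section we prove Theorem~\ref{main:A}. Let $\fL'\subset\fL$ be the sum of the annihilator of the cycle $\omega$ in $\fL_1$ and of all $\fL_g$ with $g\geq2$. It is a subalgebra, and a complement to $\CC\lambda$. By Proposition~\ref{prop:red}, the subalgebra $\fc_\rr=\fL'\cap\fL^\red$ is isomorphic to $\fc$. Let $\fc_\bb\subseteq\fL'$ be its image under the exchange of colors.

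\begin{theorem}\label{thm:free}
The natural map $\fc_\rr*\fc_\bb\to\fL'$ is an isomorphism. Thus $\fL\cong\CC\lambda\oplus(\fc*\fc)$, with $\lambda$ central.
\end{theorem}

\begin{proof}
Put $U=H^0(K_0)$, $M_\rr=H^0(K_\rr)$, and $M_\bb=H^0(K_\bb)$, with the natural maps $\pi_\rr\colon U\to M_\rr$ and $\pi_\bb\colon U\to M_\bb$. Write $\cU$ for enveloping algebras, and put $P=\cU(\fc_\rr*\fc_\bb)$. Acting on $\mathbf1$ gives maps
\[
P\longrightarrow\cU(\fL')\xrightarrow{\ \ev\ }U .
\]
We also write $\ev$ for the composition. We show that $\ev$ is injective on $\cU(\fL')$, that it is injective on $P$, and that $\dim U_g\leq\dim P_g$ for all $g$. Then both maps are bijective, and the first statement follows from the Poincar\'e--Birkhoff--Witt theorem. The second follows because $\lambda$ commutes with $\fc_\rr$ and $\fc_\bb$.

\smallskip
\emph{Step 1: injectivity on $\cU(\fL')$.} The space $U$ is a coalgebra, dual to the algebra $H_0(K_0)$. The operators $A_x$ are coderivations and $\mathbf1$ is grouplike, so $\ev$ is a map of coalgebras. By Lemma~\ref{lem:vanish}~(ii), the map $H^0(I_0)\to U$ is injective. So $\ev$ is injective on $\fL'$ by Lemma~\ref{lem:vanish}~(iii). A map of connected graded coalgebras that is injective on primitive elements is injective \cite{MM}.

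\smallskip
\emph{Step 2: injectivity on $P$.} The algebra $P$ is the free product of $\cU(\fc_\rr)$ and $\cU(\fc_\bb)$. Sorting alternating words by their last factor gives
\[
P=\CC\oplus P_\rr\oplus P_\bb,\qquad P_\rr=P\fc_\rr\cong(\CC\oplus P_\bb)\otimes\cU^+(\fc_\rr),
\]
and similarly for $P_\bb$, where $\cU^+$ is the augmentation ideal. For $x\in\fc_\rr$, the cocycle $\widehat x$ is a coboundary on the acyclic complex $K^\red$, and hence on $K_\rr$. By equivariance, $\pi_\rr\ev$ vanishes on $P_\rr$. Likewise $\pi_\bb\ev$ vanishes on $P_\bb$. In view of \eqref{eq:MV}, it suffices to prove that $\ev$ is injective on $P_\rr$ and on $P_\bb$.

We use induction on the genus $g$, and by symmetry treat only $P_\rr$. By the inductive hypothesis and \eqref{eq:MV}, the map $\pi_\rr\ev$ is injective on $\CC\oplus P_\bb$ in genus less than $g$. Suppose that $\ev(\sum_iw_iu_i)=0$ for a nonempty sum of genus $g$. Here the $w_i$ are distinct members of a homogeneous basis of $\CC\oplus P_\bb$, and the $u_i\in\cU^+(\fc_\rr)$ are nonzero and homogeneous. Apply the coproduct, and then apply $\pi_\rr$ to the first factor. Since $\pi_\rr\ev$ vanishes on $P_\rr$, we obtain, in Sweedler's notation,
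\[
\sum_i\sum_{(w_i)}\pi_\rr\ev(w_i')\otimes\ev(w_i''u_i)=0 .
\]
Let $d<g$ be the largest genus of any $w_i$. The component whose first factor has genus $d$ is the sum of $\pi_\rr\ev(w_i)\otimes\ev(u_i)$ over the $w_i$ of genus $d$. These first factors are linearly independent, so $\ev(u_i)=0$ for some $i$. This contradicts Step~1.

\smallskip
\emph{Step 3: the upper bound.} Let $\fk$ be the kernel of $H^0(I_0)\to H^0(I_\rr)$. We claim that
\begin{equation}\label{eq:k}
\dim\fk_g\leq\dim\fc_g\qquad\text{for all }g .
\end{equation}
In genus one, $I_0=K_0$ and $I_\rr=K_\rr$. Here $\dim U_1=2q-2$ by Lemma~\ref{lem:vanish}~(iii), so \eqref{eq:MV} gives $\dim\fk_1=q-1=\dim\fc_1$.

Let $g\geq2$. Then $\fk_g$ is a quotient of $H^{-1}$ of the cochains on $I_\rr$ modulo the cochains on $I_0$, and $\tree$ embeds this group into $\fs_g$. One of its classes is represented by a cochain $y$ on $I_\rr$ such that $\delta y$ is supported on graphs with neutral root. The section $\sigma$ fixes trees and does not alter the root. So $y\circ\sigma$ satisfies condition (b) of Proposition~\ref{prop:extend} with $u=\tree(y)$. Hence $\tree(y)\in\widetilde\fc_g=\fc_g$, which proves \eqref{eq:k}.

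Now consider the algebra map $H_0(K_\rr)\to H_0(K_0)$. By Lemma~\ref{lem:vanish}~(ii), the augmentation ideal of $H_0(K_\rr)$ has the same image in $H_0(I_0)$ as $H_0(I_\rr)$ has. The quotient of $H_0(I_0)$ by this image is $\fk^*$. By Lemma~\ref{lem:vanish}~(ii) again, there is a surjection
\[
H_0(K_\rr)\otimes\Sym(\fk^*)\longrightarrow H_0(K_0).
\]
Let $f$, $m$, and $s$ be the Hilbert series of $U$, $M_\rr$, and $\Sym(\fc)$. The surjection and \eqref{eq:k} give $f\leq ms$ coefficientwise, while \eqref{eq:MV} gives $f=2m-1$. Therefore $m\leq1+(s-1)m$. The series $s-1$ has nonnegative coefficients and no constant term, so induction on the coefficients gives $m\leq1/(2-s)$. Thus
\[
f\leq\frac{s}{2-s}=\frac{1}{2/s-1}.
\]
The right side is the Hilbert series of the free product of two connected algebras with Hilbert series $s$, that is, of $P$.
\end{proof}

\begin{corollary}\label{cor:main}
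For $g\geq2$ we have $W_0H_c^{2g-1}(\cR_{g,p},\CC)\cong(\fc*\fc)_g$.
\end{corollary}

\begin{proof}
The space $\cH_{g,1}(0)$ is the universal curve over $\cR_{g,p}\sqcup\cM_g$. By Harer's theorem and Poincar\'e duality, this base has no compactly supported cohomology below degree $2g-1$, with coefficients in any local system of complex vector spaces. The Leray spectral sequence then shows that pullback to the universal curve is an isomorphism on $H_c^{2g-1}$, and it respects weights. The component $\cM_g$ contributes nothing, because $H^{4g-5}(\cM_g,\QQ)=0$ by \cite{CFP,MSS}. So the left side is $\fL_g$ by Proposition~\ref{prop:compare}, and Theorem~\ref{thm:free} applies.
\end{proof}

\section{Growth and explicit calculations}\label{sec:growth}

In this section we estimate $b_{g,p}=\dim(\fc*\fc)_g$ directly from Definition~\ref{def:c}.

\begin{theorem}\label{thm:growth}
Let $g\geq2$. Then $b_{g,2}=0$, and $b_{g,p}\leq(2p)^g$ for every $p$. If $p\geq5$, then $\fc*\fc$ contains a free Lie algebra on $m=2\lfloor(p+1)/4\rfloor$ generators of genus one, so that
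\[
b_{g,p}\geq\frac1g\sum_{d\mid g}\mu(d)\,m^{g/d}.
\]
\end{theorem}

\begin{proof}
Let $p=2$. Then $\fc_1=0$. Let $u\in\widetilde\fc$ have genus at least two, and set the labels $\varepsilon_1$ and $\varepsilon_0'$ equal to zero. This is a Lie homomorphism. It sends $\cross(u)$ to $u(\varepsilon_0,\varepsilon_1')$, and it sends $\ft$ into the line spanned by $(\varepsilon_0,\varepsilon_1')$. So $u=0$, and $\fc=0$.

For any $p$, the map $\rho\circ\cross$ embeds $\fs$, as a graded vector space, into the free Lie algebra on $p$ generators. So $s\leq1/(1-pt)$, and hence $s/(2-s)\leq1/(1-2pt)$. This gives the upper bound.

Let $p\geq5$. The elements $D_a=\sum_c(\varepsilon_c,\varepsilon_{c+a})$, for $a\in\fA/\pm$, form a basis of $\widetilde\fc_1$. Let $T$ be the set of integers strictly between $p/4$ and $p/2$, so that $|T|=\lfloor(p+1)/4\rfloor$. Set all labels $\varepsilon_c$ with $c\notin\{0\}\cup T$ equal to zero. Any two elements of $T$ differ by less than $p/4$, so for $a\in T$ this homomorphism sends $D_a$ to $(\varepsilon_0,\varepsilon_a)$. Rooting at $\varepsilon_0$ shows, as for $\ft$, that these edges generate a free Lie algebra. Hence so do the $D_a$ with $a\in T$.

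The central elements $\kappa$ and $\ell_0$ are multiples of $D_0$ and $\sum_{a\in\fA}D_a$. Since $0,1\notin T$, no nonzero combination of them lies in the span of the $D_a$ with $a\in T$. So $\fc$ contains a free Lie algebra on $|T|$ generators, and $\fc*\fc$ contains one on $2|T|$ generators. The lower bound is Witt's formula.
\end{proof}

\begin{example}\label{ex:genus2}
In genus two we have $\fs_2=(\bigwedge^3R)^\fA$. Every tree in $\cross(u)$ has exactly one primed leaf or exactly one unprimed leaf. It follows from the identity $\rho\tau=\nu\rho$ on $\ft$ that $u\in\widetilde\fc$ if and only if $\nu u=u$.

For $p\geq5$ there are $(p-1)(p-2)/6$ three-element subsets of $\fA$ with sum zero. The involution $\nu$ preserves the $(p-1)/2$ subsets $\{0,a,-a\}$, and acts on the corresponding trees by $-1$. So $\dim\fc_2=(p-1)(p-5)/12$, and
\[
b_{2,p}=2\dim\fc_2+(\dim\fc_1)^2=\frac{(p-1)(p-5)}{6}+\frac{(p-3)^2}{4}.
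\]
This is the number of spheres in \cite[Theorem~C]{EHRSY}. The first term counts the classes of a single color, and the second counts the brackets of a red loop with a blue loop.
\end{example}

For $p=3$, the same calculation shows that the cyclotomic Lie algebra vanishes in genus one and two. By Theorem~\ref{main:A}, the top-weight part of $H^{4g-5}(\cR_{g,3},\QQ)$ vanishes for all $g\geq 2$ if and only if the following question has a positive answer.

\begin{question}
Is the cyclotomic Lie algebra zero for $p=3$?
\end{question}

\end{document}
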